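\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{theorem}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\newcommand{\piet}{\pi_1^{\textnormal{\'et}}}
\newcommand{\reg}{\mathrm{reg}}
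\newcommand{\m}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\bF}{\mathbb F}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\'Etale fundamental groups of splinters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a splinter of finite type over a field of characteristic $p>0$ has finite local \'etale fundamental groups, in every dimension and for every $p$. As a consequence it has a finite quasi-\'etale cover on which purity of the branch locus holds. Both statements were known for strongly $F$-regular schemes, where they depend on the positivity of the $F$-signature.
\end{abstract}
\maketitle

\section{Introduction}

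Complex klt singularities have finite local \'etale fundamental groups by a theorem of Xu \cite{Xu}, and Greb--Kebekus--Peternell \cite{GKP} deduced that klt varieties have maximal quasi-\'etale covers. In characteristic $p>0$ the local statement was proved for strongly $F$-regular rings by Carvajal-Rojas--Schwede--Tucker \cite{CST}, and the global one by Bhatt--Carvajal-Rojas--Graf--Schwede--Tucker \cite{BCGST}. These results rest on the fact that the $F$-signature is positive and is multiplied by the degree in a quasi-\'etale cover. The same mechanism underlies their extensions to finite group schemes \cite{CR,Vial} and, with the perfectoid signature, to mixed characteristic \cite{CLMST}.

A Noetherian domain is a \emph{splinter} if it is a direct summand of each of its finite extensions. Strongly $F$-regular rings are splinters. The converse is known under extra hypotheses, for instance for $\bQ$-Gorenstein rings \cite{Singh}. The splinter condition is itself about finite covers, and it is known to force quasi-\'etale covers to be tame \cite{CR,KV,Vial}. It is natural to ask whether it also forces finiteness. The $F$-signature cannot help here, because it is positive only for strongly $F$-regular rings. We answer the question by a different method.

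\begin{mainthm}[Theorem \ref{thm.local}, Corollary \ref{cor.global}]
Let $X$ be an integral scheme of finite type over a field of characteristic $p>0$ whose local rings are splinters.
\begin{enumerate}
\item[(a)] For every geometric point $x$ of $X$, the group $\piet\big((\Spec\cO_{X,x}^{\mathrm{sh}})_{\reg}\big)$ is finite, of order prime to $p$.
\item[(b)] In a tower $X\leftarrow X_1\leftarrow X_2\leftarrow\cdots$ of finite quasi-\'etale covers, each generically Galois over $X$, only finitely many maps fail to be \'etale.
\item[(c)] Some finite quasi-\'etale generically Galois cover $\widetilde X\to X$ satisfies $\piet(\widetilde X_{\reg})\cong\piet(\widetilde X)$.
\end{enumerate}
\end{mainthm}

We make no assumption on the canonical class, and we use neither resolution of singularities nor the minimal model program. Unlike \cite{CST,BCGST}, we do need $X$ to be of finite type, since we use alterations and count points. Our proof gives no explicit bound on the order of the group.

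The main step is to bound the rank of the elementary abelian subquotients $A$ of the local fundamental group. A theorem of Baudin \cite{Baudin} implies that $A$ fixes a valuation. In Section \ref{sec.lc} we move this valuation to a log canonical place of a Frobenius splitting, and we bound $|A|$ when there is no such place. In Section \ref{sec.rank} we show that an elementary abelian $\ell$-group acting on a Frobenius split function field with a suitable filtration has rank bounded in terms of the dimension alone. Thus the local fundamental group has finite rank. In Section \ref{sec.alt} we exclude infinite abelian quotients with the local Picard scheme, and non-solvable $\ell$-adic Lie quotients by counting points. The global statements then follow from a theorem of Stibitz \cite{Stibitz}.

\section{Notation and conventions}

\begin{convention}
The field $k$ is algebraically closed of characteristic $p$, and $\ell$ is a prime different from $p$. Varieties are integral and quasi-projective. A \emph{germ} $(S,\m)$ is the local ring of a normal $k$-variety of positive dimension at a closed point, and $\ord$ is its $\m$-adic order. Valuations are real and trivial on $k$ unless we say otherwise. Valuation \emph{rings} may have any rank. A scheme is called a splinter if its local rings are. A profinite group has \emph{rank} at most $r$ if all its closed subgroups are topologically generated by $r$ elements.
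\end{convention}

\begin{notation}\label{not}
\begin{enumerate}
\item[(a)] A dominant map of normal integral schemes is \emph{quasi-\'etale} if it is quasi-finite and \'etale in codimension one. We write $\pi_x$ for the group in part (a) of the Main Theorem.
\item[(b)] A \emph{splitting} of a domain $S$ is an additive map $\vp\colon S\to S$ with $\vp(f^pg)=f\vp(g)$ and $\vp(1)=1$. It extends uniquely to $K=\Frac S$ and to separable algebraic extensions of $K$. Every $\vp$-stable ideal is radical. If $S$ is essentially of finite type over $k$, then $\vp$ preserves its normalization, and there are only finitely many $\vp$-stable ideals \cite{KM,Schwede}. A \emph{test element} is a nonzero element lying in every nonzero $\vp$-stable ideal.
\item[(c)] Let $K/k$ be finitely generated. The $K^p$-bilinear form $\vp(fg)^p$ is nondegenerate, so a basis $g_i$ of $K$ over $K^p$ has a dual basis $h_i$, and
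\begin{equation}\label{eq.dual}
f=\sum_i h_i\,\vp(g_if)^p\qquad(f\in K).
\end{equation}
If $\vp$ extends to a splitting of a field $K'\supseteq K$, then applying $\vp(h_j\,\cdot)$ shows that the $g_i$ are independent over $K'^p$. Hence $K'/K$ is separable.
\item[(d)] By duality $\vp$ is a rational section of $\omega^{\otimes(1-p)}$. On a normal model of $K$ we write its divisor as $(p-1)\Delta$. The structure sheaf is $\vp$-stable exactly when $\Delta\geq0$. A smooth model with $\Delta=0$ has no proper $\vp$-stable subvarieties.
\item[(e)] Let $w$ be a divisorial valuation centered at the closed point of a germ $S$. By Izumi's theorem \cite{Rees}, $w$ and $\ord$ are bounded by multiples of each other. Any divisorial $v\geq0$ on $S$ is bounded by a multiple of $w$, because on a regular alteration the order along a divisor is at most the order at any of its points.
\end{enumerate}
\end{notation}

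An $F$-finite splinter is $F$-split and $F$-rational \cite{Smith}, and so it is normal and Cohen--Macaulay. The splinter property descends along faithfully flat maps, ascends along \'etale maps and strict henselizations, and is open on varieties \cite{DT1,DT2}. We recall the standard trace argument (cf.~\cite{CST,KV}).

\begin{lemma}\label{lem.tame}
Let $X$ be a splinter of finite type over a field of characteristic $p$. Then every $\pi_x$ has order prime to $p$, and every scheme quasi-\'etale over $X$ is a splinter.
\end{lemma}

\begin{proof}
Let $R=\cO^{\mathrm{sh}}_{X,x}\subseteq S$ be finite and quasi-\'etale. Then $\Hom_R(S,R)=S\cdot\Tr$ and $\Tr(\m_S)\subseteq\m_R$. If $S\subseteq S'$ is finite, a retraction $S'\to R$ equals $\Tr\circ\psi$ for some $S$-linear $\psi\colon S'\to S$. Since $\Tr\psi(1)=1$, the element $\psi(1)$ is a unit, so $S$ is a splinter. If $S/R$ is Galois with group $G$, then $1=\Tr\psi(1)\equiv|G|\psi(1)$ modulo $\m_S$, so $p\nmid|G|$.
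\end{proof}

\section{Log canonical places and finite group actions}\label{sec.lc}

Let $S$ be a domain essentially of finite type over $k$ with a splitting $\vp$. A \emph{filtration} is a function $\rho\colon S\to[0,\infty]$ with $\rho(0)=\infty$, $\rho(k^\times)=0$, $\rho(f+g)\geq\min(\rho(f),\rho(g))$ and $\rho(fg)\geq\rho(f)+\rho(g)$. A filtration or valuation has \emph{defect at most $a$}, where $a\geq0$, if
\[
\rho(\vp f)+a\geq\frac{\rho(f)+a}{p}\qquad\text{for all }f.
\]
For a valuation this condition passes from $S$ to $\Frac S$, and the least such $a$ is the log discrepancy (cf.~\cite{Canton}). An \emph{lc place} is a nontrivial valuation of defect $0$. If it is nonnegative on $S$, its center is $\vp$-stable, and is called an \emph{lc center}.

Suppose that $\Delta=\sum\delta_i\dv(x_i)$ near a point of a smooth model with regular parameters $x_i$. The formula for the Cartier operator on monomials shows that the monomial valuation with weights $\alpha_i$ has defect exactly $\sum\alpha_i(1-\delta_i)$. In particular, a divisorial valuation has finite defect, and it is an lc place exactly when its coefficient in $\Delta$ is $1$. By the Hurwitz formula, a tamely ramified extension of a divisorial lc place is an lc place.

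\begin{lemma}[cf.~\cite{DS}]\label{lem.monomial}
Let $v$ be an lc place of $K=\Frac S$. Then $v$ is monomial at a point of a smooth model, at which any prescribed finite set of nonzero elements of $\cO_v$ consists of units times monomials, and all monomial valuations in the same parameters are lc places. In particular the residue field of $v$ is finitely generated, and every lc center is the center of a divisorial lc place.
\end{lemma}

\begin{proof}
Let $\Gamma$ and $\kappa$ be the value group and residue field, and put $N=[\Gamma:p\Gamma][\kappa:\kappa^p]$. There are $g_1,\dots,g_N\in K$ such that for every $f\neq0$ we can write $1/f=\sum a_i^pg_i+h$ with $v(fh)>0$. If all $\vp(g_if)$ vanished, then $1=\vp(fh)$ would have positive value. So $f\mapsto(\vp(g_if))_i$ is injective, and $[K:K^p]\leq N$. As $N\leq p^{\operatorname{rat.rk}\Gamma+\operatorname{tr.deg}\kappa}$, the valuation is Abhyankar.

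By \cite{KK}, $v$ is monomial with $\bQ$-independent weights $\alpha_i$ on a smooth model where the prescribed elements and $\Delta$ are monomial. The equation $\sum\alpha_i(1-\delta_i)=0$ forces all $\delta_i=1$.
\end{proof}

For a function $h\colon S\to[0,\infty]$ put $\langle h\rangle(f)=\sup\{\min_ih(f_i): f=\sum f_i\}$. If $h$ is a convex combination of filtrations bounded by a valuation $w$, or a pointwise limit of such, then $\langle h\rangle$ is a filtration and $h\leq\langle h\rangle\leq w$. It satisfies any defect inequality that $h$ does.

\begin{lemma}\label{lem.zorn}
Let $\rho$ be a filtration of defect at most $a$, bounded above by a valuation $w$.
\begin{enumerate}
\item[(a)] For each test element $g$ there is a valuation $u\geq\rho$ of defect at most $a$ with $u(g)\leq w(g)$.
\item[(b)] If a finite group $A$ acts on $S$ preserving $\vp$, $\rho$ and $w$, there is an $A$-invariant valuation $u$ of defect at most $a$ with $\rho\leq u\leq w$.
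\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write $q=p^e$ and $\bar\rho(f)=\lim_j\rho(f^j)/j$. From $f=\vp^e(f^q)$ we get $\bar\rho\leq\rho+a$. Hence $u=\bar\rho$ satisfies
\begin{equation}\label{eq.weak}
u(f^j)=ju(f),\qquad u(\vp^ef)\geq u(f)/q-a,\qquad u(g)=\bar\rho(g)
\end{equation}
for all $f,j,e$. By Zorn's lemma take a maximal filtration $u\geq\bar\rho$ satisfying \eqref{eq.weak}.

For $h$ with $u(h)<\infty$ put $u_h(f)=\lim_j\big(u(fh^j)-ju(h)\big)$. This is a filtration with $u_h\geq u$ and $u_h(fh)=u_h(f)+u(h)$. It satisfies the first two conditions in \eqref{eq.weak}, since $\vp^e(f)h^j=\vp^e(fh^{qj})$. Maximality gives $u_g=u$. It follows that $u_h(g)=u(g)$ for every $h$, and so $u_h=u$ too. Thus $u$ is additive on products. The ideal $\{u=\infty\}$ is $\vp$-stable and misses $g$, so $u$ is a valuation.

Finally, if $\vp(f)\neq0$, put $f_1=f/\vp(f)^p$. Then $\vp^e(f_1^{(q-1)/(p-1)})=1$. Letting $e\to\infty$ in \eqref{eq.weak} gives $u(f_1)\leq(p-1)a$, which is the defect inequality for $f$.

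(b) We may take $\rho$ maximal among invariant filtrations of defect at most $a$ bounded by $w$. Let $f_1,\dots,f_N\in S$ be nonzero and let $n_i\geq0$ be integers. Apply (a) to $c\prod f_i^{jn_i}$, where $c$ is a test element. We get valuations $u\geq\rho$ of defect at most $a$ with $\sum n_i(u(f_i)-w(f_i))\leq w(c)/j$. By separation of convex sets, for each $\eps>0$ some convex combination $h$ of such valuations has $h(f_i)<w(f_i)+\eps$ for all $i$.

Take an ultralimit over the finite sets and $\eps$, and average over $A$. The result is an invariant function $h$ with $\rho\leq h\leq w$ which is additive on products and satisfies the defect inequality. Maximality gives $\langle h\rangle=\rho$. So $\rho=h$ is a valuation.
\end{proof}

\begin{proposition}\label{prop.fixedlc}
Let a finite group $A$ act on a germ $(S,\m)$, preserving a splitting and a divisorial valuation $w$ centered at $\m$. Then every lc center $P\subseteq S$ is contained in the center $Q$ of an $A$-invariant lc place, such that $S/Q$ is dominated by an $A$-stable valuation ring of $\Frac(S/Q)$.
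\end{proposition}

\begin{proof}
Let $v_0$ be a divisorial lc place with center $P$. A small multiple of $\min_{g\in A}v_0\circ g$ is bounded by $w$. Lemma \ref{lem.zorn}(b) gives an invariant lc place $v_1\leq w$ whose center contains $P$.

Apply the same lemma to $\langle(1-\eps)v_1+\eps w\rangle$. We get invariant valuations $u_\eps$ centered at $\m$, of defect $O(\eps)$, with $(1-\eps)v_1\leq u_\eps\leq w$. Their ultralimit $v$ as $\eps\to0$ is an invariant lc place with $v\geq v_1$. Let $Q$ be its center. The elements $f$ with $u_\eps(f)\geq0$ for ultrafilter-many $\eps$ form an $A$-stable valuation ring $V\subseteq\cO_v$ dominating $S$. Now intersect $V/\m_v$ with $\Frac(S/Q)$.
\end{proof}

When there are no lc centers we use a volume argument. It adapts the convexity arguments of \cite{XZ,BLQ} and the specialization of filtrations in \cite{BL}.

\begin{proposition}\label{prop.klt}
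Let $R$ be a finitely generated domain with a splitting $\vp$ and without lc centers. There is a constant $C$ with the following property. Let $S\supseteq R$ be a germ such that $\Frac S$ is finite separable over $\Frac R$ and $\vp(S)\subseteq S$. Let $A$ be an abelian group of order prime to $p$ acting faithfully on $S$ over $R$. Then $|A|\leq C$.
\end{proposition}

\begin{proof}
Put $d=\dim R=\dim S$.

\emph{Step 1: a bound on $R$.} For $0\neq b\in R$, the number $u(b)$ is bounded as $u$ runs over the valuations $u\geq0$ of $R$ of defect at most $d$. Otherwise, for a test element $c$, an ultralimit of functions $u/u(bc)$ has defect $0$ and is finite on $c$. It is then finite on $R\setminus0$, so it is an lc place.

Choose a separating transcendence basis $y_1,\dots,y_d\in R$. Let $\Phi$ be the Cartier operator of $k[y]$, taken with respect to $dy_1\wedge\dots\wedge dy_d$. Then $\Phi=\vp(\theta\,\cdot)$ for some $\theta\in\Frac R$. Hence all the valuations $u$ above satisfy $u(\Phi^eg)\geq u(g)/p^e-C_0$, with $C_0$ depending only on $R$ and $\vp$.

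Translating the $y_i$ does not change $\Phi$, so assume $y_i\in\m$. Let $g\in k[y]$ have order $j\geq1$ at the origin, and take $j<p^e\leq pj$. For a suitable monomial $y^\beta$, the polynomial $\Phi^e(y^\beta g)$ has nonzero constant term. So if all $u(y_i)>0$, then
\begin{equation}\label{eq.izumi}
u(g)\leq pC_0\,j .
\end{equation}

\emph{Step 2: a filtration of small volume.} Choose a local homomorphism $\widehat S\to k[[s]]$ whose kernel is a regular point of $\widehat S$. Let $\mathfrak P$ be the kernel of the induced map $\widehat S[[s]]\to k[[s]]$, and let $I_j\subseteq\widehat S$ be the image of $\mathfrak P^{(j)}$ modulo $s$. The local ring at $\mathfrak P$ is regular of dimension $d$, and $\widehat S[[s]]/\mathfrak P^{(j)}$ is finite free over $k[[s]]$. So $I_1=\m\widehat S$, and $I_j$ has colength $\binom{j+d-1}{d}$.

The map $\sum f_is^i\mapsto\sum\vp(f_{pi})s^i$ is $p^{-1}$-linear. By the pigeonhole principle it takes an element of order $j$ at $\mathfrak P$ to one of order at least $(j+d)/p-d$. Therefore $\rho_0(f)=\sup\{j:f\in I_j\}$ is a filtration of defect at most $d$, and $\rho_0\geq\ord$.

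Suppose that $0\neq f\in\m$ and $\rho_0(f)\geq M\ord f$ for a large integer $M$. For $j=iM\ord f$ we have $(\m^j,f^i)\subseteq I_j$. Izumi's theorem, applied to the Rees valuations of $\m$, shows that $\m^j:f^i$ lies in the integral closure of $\m^{\lfloor j(1-c_1/M)\rfloor}$, where $c_1$ depends only on $S$. Comparing colengths as $i\to\infty$ gives $1\leq e(S)\big(1-(1-c_1/M)^d\big)$. So $M$ is bounded. Hence $\rho_0$ and its $A$-translates are bounded by a divisorial valuation $w$ centered at $\m$.

\emph{Step 3: making it invariant.} Let $\mathcal C$ be the smallest set of filtrations that contains $\rho_0$ and is closed under $A$ and under $(\rho,\rho')\mapsto\langle(\rho+\rho')/2\rangle$. Its members have discrete values and defect at most $d$, and lie between $\ord$ and $w$. Fix $t>0$ and put
\[
\Theta(\rho)=\int_0^\infty\dim_k\big(S/\{\rho>\tau t\}\big)\,e^{-\tau}\,d\tau .
\]
Then $\Theta(\rho_0)=(1-e^{-1/t})^{-d}\leq(t+1)^d$.

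Any two members $\rho,\rho'$ of $\mathcal C$ have a common adapted topological basis $(f_i)$. With $x_i=e^{-\rho(f_i)/2t}$ and $x_i'=e^{-\rho'(f_i)/2t}$, we have
\[
\Theta(\rho)=\sum x_i^2,\qquad\Theta\big(\langle\tfrac{\rho+\rho'}2\rangle\big)\leq\sum x_ix_i',\qquad\Theta(\min(\rho,\rho'))=\sum\max(x_i^2,x_i'^2).
\]
Let $\Theta(\rho)$ be within $\delta$ of the infimum over $\mathcal C$, and let $\rho'$ be a translate of $\rho$. Then $\sum(x_i-x_i')^2\leq2\delta$, so $\Theta(\min(\rho,\rho'))-\Theta(\rho)\leq\sqrt{8\delta\,\Theta(\rho)}$. For $\rho_t=\min_{g\in A}\rho\circ g$, the difference $\Theta(\rho_t)-\Theta(\rho)$ is at most the sum of these $|A|$ errors. For small $\delta$ we obtain an invariant filtration $\rho_t$ of defect at most $d$ with $\Theta(\rho_t)\leq(t+1)^d+1$.

\emph{Step 4.} For each character $\chi$ of $A$ fix a nonzero eigenvector $s_\chi\in S$. By Lemma \ref{lem.zorn}(a) there is a valuation $u\geq\rho_t$ of defect at most $d$ with all $u(s_\chi)$ bounded independently of $t$. Apply \eqref{eq.izumi} to the subspace $k[y]s_\chi$ of each eigenspace. This gives $\Theta(\rho_t)\geq(1-o(1))\,|A|\,(t/pC_0)^d$ as $t\to\infty$. Hence $|A|\leq(pC_0)^d$.
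\end{proof}

\section{A rank bound for Frobenius split fields}\label{sec.rank}

\begin{theorem}\label{thm.rank}
Let $K/k$ be finitely generated of transcendence degree $n$, with a splitting $\vp$. Let $k=T_0\subseteq T_1\subseteq\cdots$ be finite-dimensional subspaces which generate the field $K$ and satisfy
\[
T_mT_{m'}\subseteq T_{m+m'},\qquad\vp(T_{pm})\subseteq T_m .
\]
If $A=(\bZ/\ell)^r$ acts faithfully on $K/k$ and preserves $\vp$ and every $T_m$, then $r$ is bounded in terms of $n$ alone.
\end{theorem}

The basic example is $T_m=H^0(W,mH)$ for an ample effective divisor $H$ on a Frobenius split projective variety $W$. In our application $\bigoplus T_m$ is not known to be Noetherian, so we work with valuations instead of a projective model.

For the proof we may assume that $n\geq1$ and, after extending scalars, that $k$ is uncountable. Put $B=\bigcup T_m$. Choosing the $g_i$ in \eqref{eq.dual} inside some $T_{pc}$ gives $T_{pm}\subseteq\sum h_i\{f^p:f\in T_{m+c}\}$. By induction, $T_m$ consists of polynomials of degree $O(m)$ in finitely many fixed elements of $K$. So $\dim T_m=O(m^n)$, and for every valuation $u$ the number
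\[
L(u)=\sup\{-u(f)/m: m\geq1,\ f\in T_m\}\geq0
\]
is finite. Moreover, there is a nonzero $b_0\in B^A$ such that $B[1/b_0]$ is a smooth finitely generated algebra with $\Delta=0$. We fix $m_0$ with $b_0\in T_{m_0-1}$, and a separating transcendence basis $y_1,\dots,y_n\in B^A$.

Let $\cP$ be the set of divisorial valuations $u$, with value group $\bZ$, such that $\vp(\cO_u)\subseteq\cO_u$. We regard $L$ and $\dv f=(u\mapsto u(f))$ as functions on $\cP$.

\begin{lemma}\label{lem.enough}
If $\dv f+mL\geq0$ on $\cP$, then $b_0f^j\in T_{jm+m_0}$ for all $j\geq0$.
\end{lemma}

\begin{proof}
Put $R=\bigoplus T_it^i\subseteq K[t]$ and $b=b_0t^{m_0}$. Extend $\vp$ by sending $gt^i$ to $\vp(g)t^{i/p}$ if $p\mid i$, and to $0$ otherwise. Since $R[1/b]=B[1/b_0][t^{\pm1}]$, every nonzero $\vp$-stable ideal of $R$ contains $b$. Conductors of overrings are $\vp$-stable. Hence the complete integral closure $R^*$ of $R$ satisfies $bR^*\subseteq R$, and so it is completely integrally closed.

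It suffices to prove that $g=ft^m$ lies in $R^*$. Prime divisors of $\Spec B[1/b_0]$ belong to $\cP$ and have $L=0$, so $g\in R[1/b]$. Suppose that $g\notin R^*$. Then $bg^j\notin R^*$ for some $j$.

The divisorial ideals of $R^*$ form a lattice-ordered group \cite[VII, \S1]{Bourbaki}, and such a group is a sublattice subgroup of a product of totally ordered groups. Projecting to a factor gives a Krull valuation $V\geq0$ on $R^*$ with $V(bg^j)<0$, and hence $V(b)>0$. If $c\in R^*$ and $cz\in R^*$, then $c\,\vp(z)=\vp(c^pz)\in\vp(R^*)$. Also $\vp(R^*)\subseteq R^*$, since $\vp(R^*)$ multiplies the conductor $R:R^*$ into itself. So the polar part of the divisor of $\vp(z)$ is at most that of $z$, and the ring of $V$ is $\vp$-stable.

The ideal $\{z\in R:V(z)\geq iV(b)\text{ for all }i\}$ is $\vp$-stable and misses $b$, so it is zero. Thus $V$ has a real coarsening $u$ with $u(b)>0$. Its ring is $\vp$-stable and $u(g)<0$. Restrict $u$ to $K$. As $L(u)\leq u(t)$, we have $u(f)+mL(u)<0$.

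If $u$ is discrete on $K$, then \eqref{eq.dual} shows that $\cO_u$ is finite over $\cO_u^p$. Its residue field then has $p$-rank $n-1$, so a multiple of $u$ lies in $\cP$, a contradiction. If the value group is dense, then $\vp(c^p\cO_u)\subseteq c\,\cO_u$ for all $c$ shows that $u$ is an lc place. Apply Lemma \ref{lem.monomial}, making $f$ and the generators of $B[1/b_0]$ monomial. Then $L$ is a finite convex, hence continuous, function of the weights. Nearby rational weights give an element of $\cP$ with $u(f)+mL(u)<0$, again a contradiction.
\end{proof}

Let $\cD$ be the space of real functions on $\cP$ whose absolute value is at most $mL+\dv f$ for some $0\neq f\in T_m$. A \emph{degree} is a $\bQ$-linear map $\gamma\colon\cD\to\mathbb R$ which vanishes on all $\dv f$ and is nonnegative on nonnegative functions. A \emph{bundle} is a finite-dimensional $K$-vector space $E$ with $\cO_u$-lattices $E_u$ for $u\in\cP$, whose distance from the lattices spanned by a fixed basis is bounded by an element of $\cD$. Subspaces, quotients, duals, tensor constructions and Frobenius pullbacks are again bundles. A nonzero $s\in E$ has a divisor $\dv s\in\cD$, measured by the lattices. Given $\gamma$, put $\deg E=\gamma(\dv s)$ for any nonzero $s\in\det E$, and
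\[
\mu^+(E)=\sup\Big\{\frac{\deg E'}{p^e\dim E'}: e\geq0,\ 0\neq E'\subseteq F^{e*}E\Big\}.
\]
This is finite, as one sees by scaling a Pl\"ucker coordinate of $E'$ to $1$.

The space $\Omega=\Omega_{K/k}$ with the lattices $\Omega_{\cO_u/k}$ is a bundle. Indeed $u(dy_i)\geq2\min(0,u(y_i))$. In the other direction, $\vp=\theta\,(dy_1\wedge\dots\wedge dy_n)^{1-p}$ is regular on $\cP$, so $u(dy_1\wedge\dots\wedge dy_n)\leq u(\theta)/(p-1)$.

\begin{lemma}[after Ramanan--Ramanathan]\label{lem.tensor}
We have $\mu^+(E_1\otimes E_2)\leq\mu^+(E_1)+\mu^+(E_2)$ and $\mu^+(\Sym^jE_1)\leq j\mu^+(E_1)$.
\end{lemma}

\begin{proof}
Let $W$ be a polynomial representation of $\mathrm{GL}\times\mathrm{GL}$ over $\bF_p$, of bidegree $(j_1,j_2)$. Taking exterior powers, it suffices to show that $\gamma(\dv s)\leq\sum j_i\mu^+(E_i)$ for $0\neq s\in W(E_1,E_2)$.

After a Frobenius pullback, Kempf's optimal flags for $s$ are defined over $K$. (They are trivial if $s$ is semistable.) Let $E_{i1},E_{i2},\dots$ be their graded pieces, starting from the smallest subspace. By \cite[Proposition 1.12]{RR}, some semi-invariant $P$ of the Levi subgroup, homogeneous of degree $N>0$, is nonzero on the leading component $\bar s$ of $s$, where
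\[
P(\bar s)\in\bigotimes_{i,a}(\det E_{ia})^{\otimes n_{ia}},\qquad n_{i1}\geq n_{i2}\geq\cdots .
\]
Since $W$ is polynomial, $n_{ia}\geq0$ and $\sum_an_{ia}\dim E_{ia}=Nj_i$. We may take $P$ to be defined over $\bF_p$. Computing in bases of the lattices adapted to the flags gives $\dv P(\bar s)\geq N\dv s$. Summation by parts now yields $N\gamma(\dv s)\leq\sum n_{ia}\deg E_{ia}\leq N\sum j_i\mu^+(E_i)$.
\end{proof}

The next proof uses the second fundamental form as in \cite{MR,Langer}. The point is that its image is spanned by exact forms.

\begin{proposition}\label{prop.slope}
For every degree $\gamma$ we have $\mu^+(\Omega)\leq0$.
\end{proposition}

\begin{proof}
We first show that a subspace $N\subseteq\Omega$ spanned by exact forms has $\deg N\leq0$. Write $N=\Omega_{K'/K^p}\otimes K$ for a field $K^p\subseteq K'\subseteq K$. For $u\in\cP$ put $\cO'=\cO_u\cap K'$. Both $\cO_u/\cO'$ and $\cO'/\cO_u^p$ have $p$-bases \cite{KN}. Therefore $N_u=\Omega_{\cO'/\cO_u^p}\otimes\cO_u$, and duality gives $\Hom_{\cO_u^p}(\cO',\cO_u^p)=(\det\Omega_{\cO'/\cO_u^p})^{\otimes(1-p)}$. The functional $f\mapsto\vp(f)^p$ is nonzero on $K'$ because $\vp(1)=1$. It is thus a nonzero element of $(\det N)^{\otimes(1-p)}$ with nonnegative divisor, as required.

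Suppose now that $\mu^+(\Omega)>0$. For $N\subseteq F^{e*}\Omega$ put $d(N)=p^{-e}\deg N$, and identify $N$ with its Frobenius pullbacks. Then $d(N+N')+d(N\cap N')\geq d(N)+d(N')$. Let $M=\sup d>0$, and let $s$ be the least dimension in which $d$ has supremum $M$. If two subspaces of dimension $s$ have $d$ close enough to $M$, so does their intersection, and hence they coincide. So $d(N)=M$ for some $N\subseteq F^{e*}\Omega$ of dimension $s$. Choose $e$ minimal and put $Q=F^{e*}\Omega/N$. By construction $\mu^+(Q)\leq0$ and $\mu^+(N^\vee)<0$.

If $e>0$, the canonical connection gives a nonzero map $N\otimes Q^\vee\to\Omega$ preserving lattices. Write $N$ as the graph of a matrix $(a_{ij})$ in a horizontal basis. The image of the map is spanned by the $da_{ij}$, so it has degree at most $0$. But by Lemma \ref{lem.tensor}, nonzero quotients of $N\otimes Q^\vee$ have positive degree. Hence $e=0$.

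The bracket and the $p$-th power on the space of derivations $Q^\vee$ define elements of $Q\otimes Q\otimes N^\vee$ and of $F^*Q\otimes N^\vee$ which lie in all the lattices. Both bundles have $\mu^+<0$, so these elements vanish. By Jacobson's correspondence $N$ is spanned by exact forms. This contradicts $\deg N>0$.
\end{proof}

By the theory of Okounkov bodies \cite{KKh,LM}, $\dim T_m^A\sim\nu m^n$ for some $\nu>0$. Multiplying by fixed eigenvectors shows that every $A$-eigenspace of $T_m$ has the same asymptotic dimension.

Expand elements of $(T_m\otimes T_m)^A$ along the diagonal, by the injective Taylor map $f\otimes g\mapsto f(y)g(y+\xi)$. Let $\cB_m\subseteq K^A[\xi]\subseteq\Sym\Omega$ be the $k$-span of their terms of lowest degree in $\xi$, and let $\cS_m$ be the $K$-span of $\cB_m$. Then $\cB_m\cB_{m'}\subseteq\cB_{m+m'}$ and $\dim_k\cB_m\sim|A|\nu^2m^{2n}$. Since each $\cO_u$ is essentially smooth, every $0\neq s\in\cB_m$ has $\dv s\geq-2mL$.

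Put $N_m=\dim_K\cS_m\leq\dim T_m$. As $\cS_m$ contains $1$ and the $\xi_i$ for large $m$, the limit of $N_m/m^n$ exists and is positive. The next lemma says that $N_m$ is a definite proportion of $\dim T_m$, however large $A$ is.

\begin{lemma}\label{lem.key}
With $C_1=2^{n+3}$ we have $\lim N_m/m^n\geq C_1^{-n}|A|\nu$.
\end{lemma}

\begin{proof}
Choose a basis of $\cS_m$ inside $\cB_m$, with wedge product $\delta_m$. By Lemma \ref{lem.tensor} and Proposition \ref{prop.slope}, $\gamma(\dv\delta_m)\leq0$ for every degree $\gamma$. Consider the $\bQ$-sublinear function on $\cD$ given by
\[
\sigma(D)=\inf\{c: jD\leq jcL+\dv f\text{ for some }j\geq1,\ f\in K^\times\}.
\]
By Lemma \ref{lem.enough} only constants have $\dv f\geq0$. Hence $L\neq0$ and $\sigma(0)=0$. Every linear functional bounded by $\sigma$ is a degree, so the Hahn--Banach theorem gives $\sigma(\dv\delta_m)\leq0$. Thus $j_m\dv\delta_m\leq j_mL+\dv f_m$ for some $j_m$ and $f_m$. Taking the product over $A$, we may assume that $f_m\in K^A$.

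Since $k$ is uncountable, a smooth model of $K^A$ has a closed point at which all $f_m$ are units and all the chosen bases are regular and independent. Let $\lambda$ be a lexicographic $\bZ^n$-valuation at that point, and extend it to $K^A[\xi]$ as the minimum over coefficients. The Okounkov body $\Lambda$ of $(T_m^A)$ with respect to $\lambda$ has volume $\nu$ and contains $0$.

Let $0\neq s\in\cB_m$, and multiply the chosen basis of $\cS_m$ by $s$. After division by a scalar of value $\lambda(s)$, these $N_m$ elements of $\cS_{2m}$ have independent reductions in the domain $k[\xi]$. So they can be completed, by members of the chosen basis of $\cS_{2m}$, to a basis with wedge product $g\delta_{2m}$, where $g\in K^A$ and $\lambda(g)=N_m\lambda(s)$. All vectors of this basis lie in $\cB_{2m}$. With $j=j_{2m}$ it follows that
\[
\dv(g^jf_{2m})\geq-j(4mN_{2m}+1)L .
\]
Lemma \ref{lem.enough} gives $\lambda(g)\in(4mN_{2m}+1)\Lambda$. As $N_{2m}/N_m\to2^n$, we get $\lambda(s)\in C_1m\Lambda$ for large $m$.

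Elements with the same value of $\lambda$ and independent reductions are independent over $K$. Hence $\dim_k\cB_m\leq N_m\cdot\#(C_1m\Lambda\cap\bZ^n)$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.rank}]
For a subgroup $C\leq A^t$, embed $\overline K\otimes(T_m^{\otimes t})^C$ in $\overline K[[\xi^{(1)},\dots,\xi^{(t)}]]$ by sending $\bigotimes f_i$ to $\prod f_i(y+\xi^{(i)})$. Let $\cG_m(C)$ be the span of the forms of lowest degree of its elements. These spaces are multiplicative in $m$, and
\begin{equation}\label{eq.dim}
\dim\cG_m(C)\sim[A^t:C]\,\nu^tm^{nt}.
\end{equation}
Write $\cG_m$ when $t=1$ and $C=A$. For a nonzero vector $\tau$ let $\deg_\tau$ be the degree of a polynomial in the direction $\tau$.

\begin{claim}\label{clm.compare}
Let $V_m$ be an increasing multiplicative family of spaces of polynomials with $\dim V_m\sim am^N$. Suppose that subspaces $V_m'\subseteq V_m$ satisfy $\liminf\dim V_m'/m^N\geq a'>0$, and that $\deg_\tau\leq dm$ on $V'_m$. Then $\deg_\tau\leq(2^Na/a')\,dm$ on $V_m$.
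\end{claim}

Indeed, put $M=\lfloor2^Na/a'\rfloor$ and suppose that $f\in V_m$ has $\deg_\tau f>Mdm$. The subspaces $f^{ij}V'_{Mjm}$ of $V_{2Mjm}$, for $0\leq i\leq M$, are then independent. Letting $j\to\infty$ gives $(M+1)a'\leq2^Na$, which is false.

The $\xi_i$ lie in some $\cG_c$. So $d(\tau)=\sup\{\deg_\tau f/m:f\in\cG_m,\ m\geq1\}$ is at least $1/c$, and it is finite by Claim \ref{clm.compare}.

\begin{claim}\label{clm.box}
There is a basis $\tau_1,\dots,\tau_n$ of $\overline K^n$ with $\prod d(\tau_i)\leq2^nn!\,\nu$.
\end{claim}

Choose $\tau_i$ outside $\Sigma_i=\operatorname{span}(\tau_1,\dots,\tau_{i-1})$ so that $d_i=d(\tau_i)$ is less than twice the infimum of $d$ outside $\Sigma_i$. The substitution $(y,\xi)\mapsto(y+\eta,\xi-\eta)$ fixes every $f(y+\xi)$. Taking coefficients in $\eta$ shows that $\cG_m$ is stable under Hasse derivatives in $\xi$.

Let $\tau\notin\Sigma_i$. Some form $f\in\cG_m$ has $\deg_\tau f>md_i/2$. Differentiating $f$ in complementary directions gives a form in $\cG_m$ of degree $\deg_\tau f$ which is nonzero at $\tau$. Finitely many such forms have no common zero outside $\Sigma_i$. After taking powers, we may assume that they all lie in one $\cG_{m_1}$ and have degree greater than $m_1d_i/2$.

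Let $g_i$ be a general linear combination of these forms, chosen in the order $i=n,\dots,1$. Then $\dim V(g_i,\dots,g_n)\leq i-1$. So the origin is an isolated zero of $g_1,\dots,g_n$, of multiplicity at least $D=\prod(m_1d_i/2)$, and hence $[\overline K(\xi):\overline K(g)]\geq D$. A basis of this extension lies in some $\cG_{c'}$. Therefore $\dim\cG_{jm_1+c'}\geq Dj^n/n!$ for all $j$, and the claim follows.

\begin{claim}\label{clm.diag}
Let $s\leq3$ and let $C\leq A^s$ be the diagonal. On $\cG_m(C)$, the degree in the direction $(\tau,\dots,\tau)$ is at most $C_2d(\tau)m$, where $C_2$ depends only on $n$.
\end{claim}

The space $\cG_{3m}(C)$ contains the product $\cG_m(\xi^{(1)})\cdot\prod_{i=2}^s\cS_m(\xi^{(i)}-\xi^{(1)})$. On this product the degree in question is at most $d(\tau)m$. By Lemma \ref{lem.key} its dimension is asymptotically at least $C_1^{-2n}|A|^{s-1}\nu^sm^{ns}$. Now apply \eqref{eq.dim} and Claim \ref{clm.compare}.

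To finish, we choose $t\leq7\log_2\ell$ and subsets $I_1,\dots,I_t$ of $\{1,\dots,t\}$, each of size at most $3$, whose indicator vectors $1_{I_j}$ span a sublattice of index $\ell$ in $\bZ^t$. To find them, start with the group $\bZ x$. Adjoining a generator $z$ with a relation $z+z'=0$ or $z+z'+z''=0$, where $z'\neq z''$ are earlier generators, does not change the group. Four such steps double a generator, and two more add $x$. Follow the binary expansion of $\ell$ to reach a generator equal to $\ell x$, and let the last relation set it to zero.

Let $C\leq A^t$ be generated by the diagonal copies of $A$ on the sets $I_j$. Then $[A^t:C]=|A|$. On the other hand $\ell\neq p$, so the vectors $\tau_i\otimes1_{I_j}$ form a basis of $\overline K^{nt}$. Passing to forms of lowest degree commutes with tensor products. So by Claim \ref{clm.diag}, the elements of $\cG_m(C)$ have degree at most $C_2d_im$ in the direction $\tau_i\otimes1_{I_j}$. Counting monomials gives
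\[
|A|\,\nu^t\leq\Big(\prod_iC_2d_i\Big)^t\leq(C_2^n2^nn!\,\nu)^t .
\]
Hence $r\leq7\log_2(C_2^n2^nn!)$.
\end{proof}

\begin{corollary}\label{cor.lcrank}
Let $A=(\bZ/\ell)^r$ act faithfully on a germ $(S,\m)$, preserving a splitting and an lc place $v$ centered at $\m$. Then $r$ is bounded in terms of $\dim S$.
\end{corollary}

\begin{proof}
The residue field $K$ of $v$ is finitely generated and inherits a splitting. Choose an invariant $0\neq z\in\m$ which clears the denominators of lifts of generators of $K$. Let $T_m$ be the image of $z^{-m}S\cap\cO_v$ in $K$. It is a finite $S$-module killed by $\m$. So Theorem \ref{thm.rank} applies to the image of $A$ in $\Aut K$. The kernel has order prime to $p$, so it embeds in $\Hom(\Gamma_v,k^\times)$, where $\Gamma_v$ is the value group. Thus it has rank at most $\dim S$.
\end{proof}

\section{Alterations and applications to the fundamental group}\label{sec.alt}

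In this section $k=\overline{\bF}_p$. We recall two theorems. A \emph{quasi-resolution} of a variety $X$ is a projective, generically purely inseparable alteration $Y/\Gamma\to X$, with $Y$ smooth and $\Gamma$ a finite group.

\begin{theorem}[de Jong {\cite[Theorem 7.3]{dJ}, \cite{dJ2}}]\label{thm.dJ}
Quasi-resolutions exist over perfect fields. Moreover, let a finite group $A$ act faithfully on a $k$-variety $X$, preserving a proper closed subset $Z$. Then there are a projective alteration $Y\to X$ with $Y$ smooth and a finite group $G\subseteq\Aut Y$ with $G/\Gamma=A$, such that $Y/\Gamma\to X$ is an equivariant quasi-resolution. The preimage of $Z$ is a strict normal crossings divisor in which distinct $G$-conjugate components are disjoint.
\end{theorem}

\begin{theorem}[Baudin {\cite[Theorem C]{Baudin}}]\label{thm.Baudin}
An $F$-rational variety over a perfect field has $\bQ_p$-rational singularities. That is, $Rf_*\bQ_p=\bQ_p$ in \'etale cohomology for every quasi-resolution $f$.
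\end{theorem}

\begin{lemma}\label{lem.fixed}
Let a finite group $A$ act on a normal variety $X$ of positive dimension and fix a closed point $x$. Assume that either
\begin{enumerate}
\item[(a)] $X$ is $F$-rational and $A$ is an $\ell$-group, or
\item[(b)] some $A$-stable valuation ring of $k(X)$ dominates $\cO_{X,x}$.
\end{enumerate}
Then $A$ fixes a divisorial valuation centered at $x$.
\end{lemma}

\begin{proof}
We may assume that the action is faithful. Apply Theorem \ref{thm.dJ} with $Z=\{x\}$. It suffices to find a subvariety of the fiber $E=Y_x$ whose $\Gamma$-orbit is $G$-stable, since we can then restrict the order along it to $k(X)$. In case (b), take the center of an extension of the valuation ring.

In case (a) we have $H^*(E,\bQ_p)^\Gamma=\bQ_p$. Descend everything to a finite field, and consider the Mayer--Vietoris spectral sequence of the strata of $E$. For a smooth projective stratum and $i>0$, the eigenvalues of Frobenius on $H^i(-,\bQ_p)$ occur in crystalline cohomology, so they differ from $1$ by \cite{KaMe}. The stabilizer of a stratum fixes each component through it. Counting the eigenvalue $1$ therefore gives
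\[
\sum_{j\geq0}(-1)^j\,\#\{\Gamma\text{-orbits of strata of codimension }j\text{ in }E\}=1 .
\]
So the $\ell$-group $A$ fixes one of these orbits.
\end{proof}

For the rest of the section, $X$ is an affine splinter $k$-variety and $x$ is a geometric point, not necessarily closed.

\begin{proposition}\label{prop.finiterank}
The group $\pi_x$ has finite rank.
\end{proposition}

\begin{proof}
Fix a splitting $\vp$ of $X$. Let $\mathcal W$ be the finite set of normalizations of $\vp$-stable subvarieties of $X$. Each $W\in\mathcal W$ has finitely many lc centers.

\begin{claim}\label{clm.good}
Each lc center $Z\subseteq W$ has a dense open subset $Z^\circ$ with the following property. For every closed $z\in Z^\circ$, some splitting $\vp(g\,\cdot)$ of $\cO_{W,z}$, with $g\in\cO_{W,z}$, has a divisorial lc place centered at $z$.
\end{claim}

Take a smooth model $W'\to W$, not necessarily proper, on which $\Delta$ is a smooth prime divisor $E$ dominating $Z$. By Notation \ref{not}(c), $k(E)/k(Z)$ is separable. After shrinking $W'$, the map $E\to Z$ is smooth, and its image $Z^\circ$ is smooth with $\Delta_{Z^\circ}=0$. Let $t_1,\dots,t_s\in\cO_{W,z}$ lift regular parameters of $Z$ at $z$, and put $g_0=(t_1\cdots t_s)^{p-1}$. Then $\vp(g_0)$ is a unit, and we take $g=g_0/\vp(g_0)^p$. Near the fiber $E_z$ the new boundary is the normal crossings divisor $E+\sum\dv t_i$. So the order along a component of $E_z$ is an lc place. This proves the claim.

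\begin{claim}\label{clm.induct}
For each $h$ there is $r_h$ with the following property. Let $X'\to X$ be quasi-\'etale with $X'$ affine. Let $A=(\bZ/\ell)^r$ act faithfully on $X'$ over $X$, and trivially on a subvariety $V$ of codimension at most $h$. Then $r\leq r_h$.
\end{claim}

We use induction, starting from $r_0=0$. The splitting $\vp$ extends to $X'$. Choose a general closed point $x'\in V$. Then every $\vp$-stable subvariety of $X'$ through $x'$ contains $V$. Also, the image of $x'$ in $X$ avoids the image of $Z\setminus Z^\circ$ whenever $\dim Z=\dim V$.

We construct subvarieties $X'=V_0\supsetneq V_1\supsetneq\cdots$, stable under $A$ and $\vp$ and strictly containing $V$. Each comes with an $A$-invariant divisorial valuation centered at a point $x_i$ over $x'$ of its normalization. For $V_0$ we use Lemmas \ref{lem.tame} and \ref{lem.fixed}(a).

Given $V_i$, let $S_i$ be the germ at $x_i$ and let $A_i$ be the image of $A$ in $\Aut S_i$. The normalization of $V_i$ is quasi-finite and dominant over some $W\in\mathcal W$. Let $z\in W$ be the image of $x_i$. By going down, a divisorial valuation of $W$ whose center contains $z$ extends to a valuation nonnegative on $S_i$. The extension is tamely ramified, by Lemma \ref{lem.tame} and Notation \ref{not}(c). There are three cases.
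\begin{enumerate}
\item[(1)] The point $z$ lies on no lc center. We apply Proposition \ref{prop.klt} to a fixed finite affine cover of the complement of the lc centers in $W$. This bounds $|A_i|$, and we stop.
\item[(2)] The point $z$ lies in some $Z^\circ$. For the splitting $\vp(g\,\cdot)$, the closed point of $S_i$ is an lc center. Proposition \ref{prop.fixedlc} and Corollary \ref{cor.lcrank} bound the rank of $A_i$, and we stop.
\item[(3)] Neither holds. Then $S_i$ has an lc center. Take $Q$ as in Proposition \ref{prop.fixedlc}, and let $V_{i+1}\subsetneq V_i$ be the subvariety under it. It contains $V$. If it were equal to $V$, the lc place would restrict to one whose center $Z\subseteq W$ contains $z$ and has dimension $\dim V$. Our choice of $x'$ would then put us in case (2). So $V_{i+1}\supsetneq V$, and Lemma \ref{lem.fixed}(b) supplies the next valuation.
\end{enumerate}
The process stops at some $V_i$, with the rank of $A_i$ bounded in terms of $(X,\vp)$. The kernel of $A\to A_i$ acts trivially on $V_i$, so it has rank at most $r_{h-1}$. This proves the claim.

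By spreading out, every elementary abelian subquotient of $\pi_x$ acts faithfully on some $X'$ as above and fixes a closed point. So in every finite quotient of $\pi_x$, all subgroups of prime power order are generated by $r_{\dim X}$ elements. By the theorem of Guralnick and Lucchini \cite{Gur,Luc}, which uses the classification of finite simple groups, all subgroups are generated by $r_{\dim X}+1$ elements.
\end{proof}

\begin{proposition}\label{prop.ab}
The abelianization of $\pi_x$ is finite.
\end{proposition}

\begin{proof}
Let $f\colon Y'=Y/\Gamma\to X$ be a quasi-resolution. Its geometric fibers are connected. We first show that $R^1f_*\bQ_\ell=0$. Equivalently, $\Pic^0$ of every geometric fiber is unipotent. Suppose instead that $\eta$ is a generic point of the support.

If $\eta$ has codimension at most one, then $f$ is finite over $\eta$, which is absurd. In codimension two, $\cO^{\mathrm{sh}}_{X,\eta}$ is a rational surface singularity, so its class group is finite \cite{Lipman}. Hence $H^1(-,\bQ_\ell)$ vanishes on its punctured spectrum. The stalk at $\eta$ injects into this group because $Y'$ is normal, so this case is impossible too.

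So $\eta$ has codimension at least three. Localize $X$ so that $\eta$ becomes a closed point of a variety over a finitely generated extension $k_1$ of $k$. Let $k_2\supseteq\overline k_1$ be uncountable and algebraically closed. Let $\widehat R$ be the complete local ring of the base change to $k_2$ at a point over $\eta$, and let $U$ be its punctured spectrum. Since $\widehat R$ is Cohen--Macaulay, $H^2_\m(\widehat R)=0$. By Boutot \cite[Chapter II]{Boutot}, $\Pic U$ is the group of $k_2$-points of the local Picard scheme over $\overline k_1$. That scheme is locally of finite type with tangent space $H^2_\m=0$, so it is \'etale. Thus $\Pic U$ equals the Picard group of the punctured henselization over $\overline k_1$, which is countable.

Let $\widehat Y$ be the normalization of $(Y'\times_X\Spec\widehat R)_{\mathrm{red}}$. The normalization map is a universal homeomorphism, because being geometrically unibranch is preserved by extension of the ground field and by completion. The closed fiber $E$ of $\widehat Y$ has $H^1(E,\bQ_\ell)\neq0$, so $\Pic^0(E)$ contains a nonzero semiabelian variety $J$. Given $L_0\in J(k_2)$, choose $L_j\in J(k_2)$ with $L_{j+1}^p\cong L_j$. The bundles $F^{j*}L_j$ on the Frobenius neighborhoods of $E$ are compatible, so $L_0$ extends to a line bundle $L$ on $\widehat Y$.

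The bundle $L$ is numerically trivial on all fibers. By the choice of $\eta$ it is torsion on the fibers over $U$. In characteristic $p$, a line bundle that is semiample on all fibers of a projective morphism is relatively semiample \cite{CT}. Hence, over $U$, a power of $L$ descends to the Stein factorization, and a further $p$-power descends to $U$. The line bundles on $\widehat Y$ that come from $\Pic U$ away from $E$ form a countable group. So every element of $J(k_2)$ has a positive multiple in a fixed countable group. This is absurd, and $R^1f_*\bQ_\ell=0$.

Now base change $Y'$ to $\cO^{\mathrm{sh}}_{X,x}$, and put $R'=H^0(Y',\cO)$, a purely inseparable extension of that ring. By Kummer theory and Proposition \ref{prop.finiterank}, it suffices to bound the exponent of the prime-to-$p$ torsion of $\Cl(R')$. By proper base change and the above, the prime-to-$p$ torsion of $\Pic Y'$ is finite.

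Multiplication by $|\Gamma|$ makes every Weil divisor on $Y'$ Cartier. By the negativity lemma, the exceptional Cartier divisors inject into the finitely generated free group of numerical classes. Let $a$ be their index in its saturation. Let $D$ be the strict transform of a class of order $n$ prime to $p$. Then $a|\Gamma|D$ is numerically equivalent to an exceptional Cartier divisor $D'$. By negativity again, $a|\Gamma|D-D'$ is $n$-torsion in $\Pic Y'$. This bounds $n$.
\end{proof}

\begin{proposition}\label{prop.solv}
The maximal pro-$\ell$ quotient $P$ of $\pi_x$ is virtually solvable.
\end{proposition}

\begin{proof}
Let $j\colon X_{\reg}\to X$ be the inclusion. The sheaves $R^ij_*\bF_\ell$ are constructible. So if $x'$ is a general closed point in the closure of $x$, the specialization maps on their stalks are isomorphisms. The induced map between the maximal pro-$\ell$ quotients of $\pi_x$ and $\pi_{x'}$ is then bijective on $H^1(-,\bF_\ell)$ and injective on $H^2(-,\bF_\ell)$. Hence it is an isomorphism, and we may assume that $x$ is closed.

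Descend $X$ to a splinter $X_0$ over $\bF_q$ with $x$ rational. Let $\Pi$ be the fundamental group of the regular locus of the henselization $R_0=\cO^{\mathrm h}_{X_0,x}$. It is an extension of $\widehat\bZ$ by $\pi_x$. Having finite rank, $P$ is an $\ell$-adic Lie group \cite{DDMS}. Let $\mathfrak s$ be the semisimple quotient of its Lie algebra, and let $\Ad\colon\Pi\to\Aut\mathfrak s$ be given by conjugation. We must show that $\mathfrak s=0$.

\begin{claim}\label{clm.eigen}
As $\sigma\in\Pi$ runs over the lifts of Frobenius, the eigenvalues of $\Ad\sigma$ lie in a finite set.
\end{claim}

An open subgroup containing $\sigma$ defines a cover of $R_0$ with residue field $\bF_q$. By Lemma \ref{lem.tame}, this cover is the henselization of a splinter variety at an $\bF_q$-point. By Theorem \ref{thm.Baudin} and the trace formula modulo $p$ \cite{SGA45}, the number of $\bF_q$-points over that point on any quasi-resolution is $1$ modulo $p$. So on every projective birational model the set of such points is finite and nonempty. Take the inverse limit over all open subgroups, \'etale neighborhoods and models. We get a valuation ring of the fixed field of $\sigma$ which dominates $R_0$ and has residue field $\bF_q$. Extend it to a valuation ring $V$ of an algebraic closure. Since $\overline{\langle\sigma\rangle}$ maps isomorphically to $\widehat\bZ$, a Frobenius element $\tilde\sigma$ in the decomposition group of $V$ maps to $\sigma$.

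Fix once and for all a regular alteration $Y_0\to X_0$, of degree $N$, on which the preimage of the singular locus lies in a strict normal crossings divisor $D$. The element $\tilde\sigma^{N!}$ fixes the function field of $Y_0$. So the center $y$ of $V$ on $Y_0$ is one of the finitely many points over $x$ with residue field inside $\bF_{q^{N!}}$. Moreover, $\sigma^{N!}$ is conjugate into the image of $\piet(\Spec\cO^{\mathrm h}_{Y_0,y}\setminus D)$, within a single coset of the inertia group.

The image of the inertia group has order prime to $p$. By Abhyankar's lemma it is abelian, and Frobenius acts on it by raising to a power of $q$. So it acts on $\mathfrak s$ quasi-unipotently, and through a finite quotient on the semisimplification. This proves the claim.

The group $\Ad(\pi_x)$ is open in $\Aut\mathfrak s$. So the Zariski closure of the image of the Frobenius coset contains a component of the algebraic group $\Aut\mathfrak s$. Over $\overline\bQ_\ell$ this component contains an automorphism $\theta$ preserving a pinning $(e_\alpha)$. Let $h(t)$ be the element of the adjoint torus that scales each simple root vector $e_\alpha$ by $t$. If $\mathfrak s\neq0$, then $h(t)\theta$ has eigenvalue $t$ on $\sum e_\alpha$, for every $t\neq0$. This contradicts Claim \ref{clm.eigen}.
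\end{proof}

\section{Maximal quasi-\'etale covers}

\begin{theorem}\label{thm.local}
Let $X$ be a splinter of finite type over a field $\kappa$ of characteristic $p>0$. Then $\pi_x$ is finite, of order prime to $p$, for every geometric point $x$.
\end{theorem}

\begin{proof}
We may assume that $X$ is affine and integral. The order is prime to $p$ by Lemma \ref{lem.tame}.

Suppose first that $\kappa=\overline\bF_p$. By Lemma \ref{lem.tame} and purity, each open subgroup of $\pi_x$ is again a local fundamental group of a splinter variety. So it has finite abelianization by Proposition \ref{prop.ab}. Consequently, every virtually solvable quotient of an open subgroup is finite.

A profinite group of finite rank has closed normal subgroups $C\leq N$, with $C$ pronilpotent, $N/C$ solvable and $N$ open \cite[Theorem 8.4.1]{Wilson}. By Proposition \ref{prop.finiterank} this applies to $\pi_x$, and it follows that $C$ is open. As the abelianization of $C$ is finite, $C$ is the product of finitely many Sylow subgroups. Each of them is a maximal pro-$\ell$ quotient of $C$. So it is virtually solvable by Proposition \ref{prop.solv}, and hence finite.

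In general, write $X=X_0\otimes_{\kappa_0}\kappa$ and $X_{\reg}=U_0\otimes_{\kappa_0}\kappa$ with $\kappa_0$ finitely generated. By descent $X_0$ is a splinter, and $U_0$ is regular with complement of codimension at least two. By openness, $X_0$ is a localization of a splinter $\bF_p$-variety. So its strict henselizations are those of splinter $\overline\bF_p$-varieties, and its local fundamental groups are finite.

Let $j\colon U_0\to X_0$ be the inclusion and let $G$ be a finite group of order prime to $p$. Up to a purely inseparable extension, $\kappa$ is a filtered union of smooth algebras over the perfect closure of $\kappa_0$. By smooth base change \cite[XVI]{SGA4}, the formation of $R^1j_*G$ therefore commutes with extension to $\kappa$. By purity, every finite quotient of $\pi_x$ is thus a quotient of the local fundamental group of $X_0$ at the image of $x$.
\end{proof}

\begin{corollary}[cf.~{\cite[Main Theorem]{BCGST}}]\label{cor.global}
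Let $X$ be an integral splinter of finite type over a field of characteristic $p>0$. In every tower of finite quasi-\'etale covers that are generically Galois over $X$, all but finitely many maps are \'etale. There is a finite quasi-\'etale generically Galois cover $\widetilde X\to X$ such that $\piet(\widetilde X_{\reg})\to\piet(\widetilde X)$ is an isomorphism. The scheme $\widetilde X$ is again a splinter, and the inertia groups of $\widetilde X\to X$ have order prime to $p$.
\end{corollary}

\begin{proof}
For a normal scheme of finite type over a field, Stibitz \cite[Theorem 1]{Stibitz} shows that the first two assertions hold as soon as every $\pi_x$ has finite image in $\piet(X_{\reg})$. So they follow from Theorem \ref{thm.local}. The last assertion is Lemma \ref{lem.tame}.
\end{proof}

\end{document}
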